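# Succinct convex greedy drawings of 3-connected planar graphs

Claude

*Autonomous unpublished manuscript*

We show that every 3-connected planar graph on $n$ vertices has a planar drawing in which every face is strictly convex, greedy routing with the Euclidean distance always succeeds, and every coordinate is an integer of $O(\log n\log\log n)$ bits. For any fixed $\varepsilon>0$, the drawing can be chosen so that a memoryless greedy rule has routing ratio at most $2+\varepsilon$. Thus planar greedy drawings, and even convex ones, can always be made succinct.

## 1 Introduction

The simplest way to route a message in a geometric graph is to hand it to a neighbour that is closer to the destination. A straight-line drawing is *greedy* if such a neighbour always exists. Papadimitriou and Ratajczak [16] conjectured that every 3-connected planar graph has a greedy drawing in the Euclidean plane. In the conference version of their paper, they also conjectured that the drawing can be *convex*: planar, with every face bounded by a convex polygon. Dhandapani [7] proved this for triangulations. Leighton and Moitra [14] and Angelini et al. [2] settled the first conjecture, using drawings that may have crossings. Da Lozzo et al. [5] later removed the crossings, but their faces need not be convex.

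Since coordinates serve as addresses, they should be short. A drawing is called *succinct* if it uses a polylogarithmic number of bits per vertex. None of the constructions above guarantees this, and some trees have greedy drawings but no succinct ones [1]. Succinct schemes have been obtained by moving to the hyperbolic plane [8], by giving up Cartesian coordinates [12], or by replacing the Euclidean distance with another function [13, 19]. Cao et al. [4] claimed that planar greedy drawings can require exponential area. Da Lozzo et al. [6] refuted their example and asked whether succinctness and planarity can be achieved together. More specifically, they asked for planar, and possibly convex, greedy drawings on a grid of polynomial size.

We would also like the routes to be short. The *routing ratio* of an algorithm is the largest ratio between the length of a route and the distance between its endpoints. Bose et al. [3] (see Chapter 4 of Verdonschot's thesis [18]) gave a local algorithm with routing ratio $5/\sqrt3$ for the half-$\Theta_6$-graph. By Schnyder's embedding [17], this applies to a drawing of any triangulation with $O(\log n)$ bits per coordinate. Their algorithm is not greedy, and it does not cover other 3-connected planar graphs.

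We show that one drawing can meet all of these demands.

**Theorem 1.** *Let $G$ be a 3-connected plane graph with $n$ vertices and let $0<\varepsilon\le1$. Then $G$ has a planar straight-line drawing, with the given embedding, such that*

1. *every face, including the outer face, is bounded by a strictly convex polygon;*
2. *for any two distinct vertices $s$ and $t$, there is a neighbour $u$ of $s$ with*
$$|st|-|ut|\ \ge\ \frac{|su|}{2+\varepsilon};$$
3. *all coordinates are integers of $O(\log n\cdot\log(\varepsilon^{-1}\log n))$ bits.*

By the second property the drawing is greedy, so the theorem contains the convex conjecture. Moreover, suppose that we always forward the message to the neighbour $u$ that maximizes $(|st|-|ut|)/|su|$. Summing the inequality along the route shows that this rule has routing ratio at most $2+\varepsilon$.

For fixed $\varepsilon$, the number of bits is within a factor $O(\log\log n)$ of what is needed to give the vertices distinct addresses. This answers the question of Da Lozzo et al. for succinct drawings. It falls short of a polynomial grid, as ours has side length $n^{O(\log\log n)}$.

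Our main tool is Felsner's extension of Schnyder woods to 3-connected graphs [9]. The idea of combining Schnyder's regions with a Sperner-type argument comes from Dhandapani [7], who used it to choose face weights. We use it to split the graph recursively into two or three parts of balanced size (Section 3). We then place small drawings of the parts at the corners of a triangle (Section 4). Every edge ends up almost parallel to one of three lines, as in the drawings of planar 3-trees by Nöllenburg et al. [15]. The small deviations from these lines make the faces convex (Section 5), while the choice of line makes the drawing greedy (Section 6).

## 2 Preliminaries

Indices in $\{1,2,3\}$ are taken modulo 3. We always traverse a bounded face counter-clockwise, so that it lies to our left.

Choose vertices $a_1,a_2,a_3$ in counter-clockwise order on the outer face of $G$. Surround $G$ by a triangle $h_1h_2h_3$ and add the edges $a_jh_j$. The resulting plane graph $G^+$ is 3-connected. Unless stated otherwise, a *face* is a bounded face of $G^+$. The face incident to $h_{m+1}h_{m-1}$ is denoted by $o_m$. All other faces are inner faces of $G$.

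**Theorem 2** (Felsner [9]; see also [10, Chapter 2]). *The edges of $G^+$ can be directed, each in one or both directions, and each direction can be given a colour in $\{1,2,3\}$, such that the following holds.*

**(S1)** *Every vertex $v$ of $G$ has exactly one outgoing edge of each colour. Following colour $j$ from $v$ gives a path $P_j(v)$ to $h_j$, and these three paths share only $v$.*

*Let $R_j(v)$ be the closed region bounded by $P_{j+1}(v)$, $P_{j-1}(v)$ and $h_{j+1}h_{j-1}$. For a face $f$, define the label $\ell(f,v)$ to be the index $j$ with $f\subseteq R_j(v)$, and put $\ell(f,h_j)=j$.*

**(S2)** *If an edge is directed from $v$ to $u$ with colour $j$, then $\ell(f,u)\in\{\ell(f,v),j\}$ for every face $f$.*

**(S3)** *Around every face $f$, the labels $\ell(f,v)$ of its vertices form three non-empty intervals of 1's, 2's and 3's, in counter-clockwise order.*

Property (S2) is the usual statement that $R_i(u)\subseteq R_i(v)$ for $i\ne j$. Let $V_j(f)$ be the set of vertices $v$ with $\ell(f,v)=j$. By (S2), this set contains $P_j(v)$ whenever it contains $v$, so it induces a connected subgraph. Note that $V(G)\subseteq V_m(o_m)$.

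By (S3), each face $f$ has exactly one edge whose endpoints have labels $m+1$ and $m-1$. We call it the *$m$-gate* of $f$. If $f\ne o_m$, the face on the other side of this edge is the *$m$-parent* of $f$.

**Lemma 3.** *Let $g$ be the $m$-parent of $f$.*

*(a) If $\ell(g,v)\neq\ell(f,v)$, then $\ell(g,v)=m$, and the $m$-gate of $f$ lies on $P_l(v)$, where $l$ is the index different from $m$ and $\ell(f,v)$.*

*(b) At least one endpoint of this gate has label $m$ in $g$.*

*Proof.* Let the gate be $xy$, where $\ell(f,x)=m+1$, so that $f$ lies to the left of the edge from $x$ to $y$. By (S2), the gate can only be directed from $x$ to $y$ with colour $m-1$, or from $y$ to $x$ with colour $m+1$.

The label of $v$ changes only if the gate lies on one of its three paths. The regions to the left and right of $P_j(v)$ are $R_{j-1}(v)$ and $R_{j+1}(v)$, respectively. So if the gate lies on $P_{m-1}(v)$, the label changes from $m+1$ to $m$, and if it lies on $P_{m+1}(v)$, it changes from $m-1$ to $m$. This proves (a). The gate is an outgoing edge of some vertex $v$ of $G$, and this vertex proves (b). $\square$

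The *$m$-walk* from $f$ is the sequence of faces obtained by repeatedly moving to the $m$-parent. These walks are the paths of the dual Schnyder wood [11]. By Lemma 3, the set $V_m$ grows strictly along the walk, while the other two sets can only shrink. Hence the walk repeats no face and ends at $o_m$.

**Lemma 4.** *The edges between $V_{m+1}(f)$ and $V_{m-1}(f)$ are exactly the $m$-gates of the faces on the $m$-walk from $f$. Each of these faces traverses its gate from $V_{m+1}(f)$ to $V_{m-1}(f)$. No face other than $f$ lies on two of the three walks.*

*Proof.* A vertex with label $m\pm1$ in a face of the walk has the same label in $f$, by Lemma 3. So the gates join the stated sets in the stated direction. The three walks therefore give three edge-disjoint paths in the dual graph, from $f$ to the outer face. Deleting the edges that they cross leaves at least three components, and more than three if two of the paths meet elsewhere. Since the three sets $V_j(f)$ remain connected, they are the components. $\square$

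To certify planarity, we use the following standard criterion.

**Lemma 5.** *Suppose that, in a straight-line drawing of $G$, the edge directions around every inner face increase strictly and make exactly one full turn. Suppose that the same holds for the outer cycle, traversed counter-clockwise. Then the drawing is planar, has the given embedding, and all its faces are strictly convex.*

*Proof.* None of these polygons can turn by $\pi$ or more at one vertex. If it did, all its edges would point into a closed half-plane, at least one of them into the interior, and they could not sum to zero. So each polygon is strictly convex and oriented counter-clockwise.

Extend the drawing to a map on the disc bounded by the outer cycle that is a homeomorphism on each face. Winding numbers add up, so a generic point is covered once if it lies inside the outer polygon, and not at all otherwise. Adjacent faces lie on opposite sides of their common edge, and the faces at an inner vertex wind around it at least once. Thus the map is open on the interior of the disc. If two interior points had the same image, some generic point would be covered twice. Interior points are also mapped to the interior of the outer polygon, so the map is injective. $\square$

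## 3 A balanced decomposition

A *cluster* is a non-empty set $C$ that induces a connected subgraph, and that is obtained by intersecting $V(G)$ with any number of sets of the form $V_j(f)$.

**Observation 6.** *The complement of a cluster $C$ in $G^+$ is connected. If $v\in C$, then $P_j(v)$ does not return to $C$ after leaving it.*

*Proof.* A vertex $w\in V(G)\setminus C$ lies in some set $V_j(f)$ that is disjoint from $C$, and $P_j(w)$ stays in that set until it reaches the outer triangle. For the second claim, (S2) shows that each label $\ell(f,\cdot)$ changes at most once along $P_j(v)$. $\square$

A face is *inside* $C$ if all its vertices are in $C$. It is a *boundary face* if some, but not all of them are. The faces inside $C$ are exactly the bounded faces of $G[C]$.

Since $C$ and its complement are both connected, the edges leaving $C$ are dual to a simple cycle, which visits every boundary face once. We call it the *boundary cycle*. It follows that the vertices of a boundary face that lie in $C$ form a single path, the *trace* of the face. When we traverse the face, we follow its trace clockwise around $C$.

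We think of a cluster as a triangle. A *frame* for $C$ consists of three boundary faces $\kappa_1,\kappa_2,\kappa_3$, called *corners*, in counter-clockwise order, together with a *side* $\sigma(\varphi)\in\{1,2,3\}$ for every boundary face $\varphi$. They must satisfy three conditions.

**(F1)** Every vertex of $C$ has label $m$ in $\kappa_m$.

**(F2)** No vertex of $C$ has label $\sigma(\varphi)$ in $\varphi$.

**(F3)** The boundary faces strictly between $\kappa_{m+1}$ and $\kappa_{m-1}$, on the arc that avoids $\kappa_m$, have side $m$.

In particular, $\sigma(\kappa_m)\ne m$. The *port* $p_m(C)$ is the first vertex of the trace of $\kappa_m$ if $\sigma(\kappa_m)=m+1$, and the last vertex otherwise. It will be the only vertex of $C$ that cannot move in a certain direction within $C$.

We start with the cluster $V(G)$, framed by $\kappa_m=o_m$ and $\sigma(o_m)=m+1$.

### 3.1 Choosing a face

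**Lemma 7.** *Let $C$ be a framed cluster with $N\ge2$ vertices. There is a face $f$, inside $C$ or on its boundary, such that $|C\cap V_j(f)|\le(2N+1)/3$ for all $j$. If $f$ is a boundary face, it can be chosen so that both endpoints of its $\sigma(f)$-gate are in $C$.*

*Proof.* Suppose that there is no such face. Colour each face $f$ incident to $C$ with the index $j$ for which $|C\cap V_j(f)|>(2N+1)/3$. The corner $\kappa_m$ gets colour $m$, and no face with side $m$ gets colour $m$. In the dual graph, the boundary cycle encloses a disc with one cell for each vertex of $C$. Triangulate these cells. By Sperner's lemma, some vertex $v\in C$ is incident to faces $f_1,f_2,f_3$ with colours $1,2,3$.

The sizes of the three sets $C\cap V_j(f_j)$ sum to more than $2N+1$, so these sets have at least two vertices in common. Let $u\neq v$ be one of them. Then $f_j\subseteq R_j(u)$ for all $j$, so $v$ lies in all three regions of $u$. But the only point with this property is $u$, which is a contradiction.

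Now suppose that $f$ is a boundary face, and let $i=\sigma(f)$. As $(2N+1)/3<N$, the cluster meets both $V_{i+1}(f)$ and $V_{i-1}(f)$. By Lemma 4, some gate on the $i$-walk from $f$ has both endpoints in $C$. Let $g$ be the first face of the walk with such a gate. Either $g=f$, or the walk enters $g$ through an edge with an endpoint outside $C$. In both cases $g$ is a boundary face. Its trace contains the labels $i+1$ and $i-1$, so $\sigma(g)=i$. By Lemma 3, the faces $f$ and $g$ give the same labels to all vertices of $C$, so we can replace $f$ by $g$. $\square$

### 3.2 Splitting a cluster

Let $f$ be the face given by Lemma 7. We split $C$ into the *parts* $C_j=C\cap V_j(f)$. A colour $m$ is *active* if $C_{m+1}$ and $C_{m-1}$ are both non-empty. If $f$ is inside $C$, all colours are active. Otherwise $C_{\sigma(f)}$ is empty and only $\sigma(f)$ is active.

For an active colour $m$, the $m$-walk from $f$ starts by crossing an edge of $G[C]$. It then passes through faces inside $C$, if any, until it reaches a boundary face. We call this face the *exit* $x_m$, and denote the gate through which the walk enters it by $e_m$.

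**Lemma 8.** *If $m$ is active, then $\sigma(x_m)\ne m$ and $x_m\ne\kappa_{m\pm1}$. The edges between $C_{m+1}$ and $C_{m-1}$ are exactly the gates crossed on the way from $f$ to $x_m$. Furthermore, every non-empty part is a cluster.*

*Proof.* By Lemma 3(b), an endpoint $v\in C$ of $e_m$ has label $m$ in $x_m$. This gives the first claim.

Suppose that the walk crosses another edge of $G[C]$ after reaching $x_m$, and let $g$ be the first face from which it does so. Then $g$ is a boundary face whose trace contains the labels $m+1$ and $m-1$, so $\sigma(g)=m$. But $v$ still has label $m$ in $g$, contradicting (F2). The second claim now follows from Lemma 4.

In the dual of $G[C]$, the crossed edges form three internally disjoint paths from $f$ to the unbounded face if $f$ is inside $C$, and one cycle otherwise. Deleting them leaves three or two components, respectively. These must be the non-empty parts. $\square$

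For an active colour $m$, the index $\sigma(x_m)$ is one of $m+1$ and $m-1$. We say that the part with this index *follows* the other one of $C_{m+1}$ and $C_{m-1}$, and that the other one *leads* it. So of any two non-empty parts, exactly one leads the other.

**Lemma 9.** *The non-empty parts can be framed such that the following holds.*

*(a) Every boundary face of $C$ keeps its side.*

*(b) A face strictly between $f$ and $x_m$ on the $m$-walk has side $m+1$ in $C_{m-1}$, and side $m-1$ in $C_{m+1}$.*

*(c) Let $j\ne m$. If $m$ is active and $\sigma(x_m)=j$, then $p_m(C_j)$ is an endpoint of $e_m$. Otherwise $p_m(C_j)=p_m(C)$.*

*(d) The port $p_m(C_m)$ has a neighbour in another part. If $C_m$ leads some part, then it has a neighbour in a part that $C_m$ leads.*

*Proof.* For an inactive colour $m$, put $x_m=f$. In that case $f$ is not a corner, and its side is different from $m$. So for every $m$, the face $x_m$ lies on the open arc from $\kappa_{m+1}$ to $\kappa_{m-1}$ that contains $\kappa_m$.

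Go clockwise around $C$. By Lemmas 4 and 8, we pass from $C_{m-1}$ to $C_{m+1}$ at each active exit $x_m$. If $f$ is a boundary face with side $i$, we also pass from $C_{i+1}$ to $C_{i-1}$ at $f$. The part changes nowhere else. Thus the boundary cycle of a non-empty part $C_m$ consists of the following pieces, in clockwise order:

- the arc from $x_{m-1}$ to $x_{m+1}$ of the boundary cycle of $C$;
- the $(m+1)$-walk, backwards from $x_{m+1}$ to $f$;
- the $(m-1)$-walk, from $f$ to $x_{m-1}$.

Order the boundary faces of $C$ clockwise, starting at $\kappa_m$. Then $\kappa_{m-1}$ and $x_{m-1}$ both come before $\kappa_{m+1}$, and $\kappa_{m-1}$ comes before $x_{m+1}$. Also $x_{m-1}$ comes before $x_{m+1}$. Otherwise both would lie strictly between $\kappa_{m-1}$ and $\kappa_{m+1}$, and so would $x_m$, which is impossible.

We now frame $C_m$. Its corner $m$ is $f$. Its corner $m-1$ is the later of $x_{m-1}$ and $\kappa_{m-1}$, and its corner $m+1$ is the earlier of $x_{m+1}$ and $\kappa_{m+1}$. We assign sides according to (a) and (b). If $f$ is inside $C$, we pick another part $C_l$, one that $C_m$ leads if possible, and give $f$ the side different from $m$ and $l$.

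By the previous two paragraphs, the corners are in the right order and (F3) holds. Condition (F2) is inherited for old boundary faces, is clear for $f$, and follows from Lemma 3 for the faces on the walks. Condition (F1) is clear, except when an exit $x_{m\pm1}$ replaces the old corner. Such an exit has side $m$, so no vertex of $C_m$ has label $m$ in it. By Lemma 3, they all have label $m\pm1$, as required.

For (c), suppose that $m$ is active and $\sigma(x_m)=m+1$. Then $x_m$ is equal to $\kappa_m$ or comes just after it, on side $m+1$. The corner $m$ of $C_{m+1}$ is therefore $x_m$, and its port is the first vertex of its trace, which is an endpoint of $e_m$. The part $C_{m-1}$ keeps the corner $\kappa_m$ and contains the old port. The case $\sigma(x_m)=m-1$ is symmetric. If $m$ is inactive, the non-empty one of $C_{m\pm1}$ contains the whole trace of $\kappa_m$, and keeps this corner and its port.

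For (d), let $l$ be the index different from $m$ and from the side of $f$ in $C_m$. By the definition of ports, $p_m(C_m)$ is an endpoint of the gate of $f$ that joins $C_m$ to $C_l$. $\square$

We split recursively until all clusters are single vertices, and call the result the *hierarchy*. The cluster $V(G)$ has depth 0. By Lemma 7, the quantity $|C|-1$ shrinks by a factor of at least $3/2$ in each split. So no cluster has depth greater than
$$L=\lceil\log_{3/2}n\rceil .$$

## 4 The drawing

We use the parameters
$$\omega=\frac\pi3,\qquad \alpha=\frac{\varepsilon}{100},\qquad \Delta=\frac\alpha L,\qquad \eta=\frac{\Delta}{8n},\qquad \rho=\frac{\alpha^2\Delta}{200}.$$
The six multiples of $\omega$ are the directions $\nu_j=2j\omega$ and $\bar\nu_j=\nu_j+\pi$. For $j\neq k$, the directions $\nu_j$ and $\bar\nu_k$ are $\omega$ apart. The *sector* $S_k$ is the open interval of directions from $k\omega$ to $(k+1)\omega$.

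**Directions.** For a face $\varphi$, let $b(\varphi)$ be the number of clusters in the hierarchy that $\varphi$ is inside, and put
$$\beta(\varphi)=2\alpha-b(\varphi)\Delta .$$

Consider the split of a cluster at depth $d$, and an active colour $m$. The exit has $b(x_m)\le d\le L-1$, so $\alpha+\Delta\le\beta(x_m)\le2\alpha$. The edges of $x_m$ with an endpoint labelled $m$ form a path. Number them $1,2,\dots$ in the order in which $x_m$ traverses them. Let $r$ be the number of $e_m$, negated if $x_m=o_m$. Then $|r\eta|\le\Delta/4$.

The direction that we want from $C_{m-1}$ to $C_{m+1}$ is
$$
\theta_m=\begin{cases}(2m+1)\omega+\beta(x_m)+r\eta&\text{if $C_{m-1}$ leads $C_{m+1}$,}\\[2pt]
(2m+2)\omega-\beta(x_m)+r\eta&\text{if $C_{m+1}$ leads $C_{m-1}$.}\end{cases}
$$
It lies in $S_{2m+1}$, near the lower end in the first case and near the upper end in the second.

**Lemma 10.** *There is a drawing of $G$ in which every cluster at depth $d$ has diameter at most $2\rho^d$, and in which the following holds for its split and every active colour $m$.*

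*(a) If $u\in C_{m-1}$ and $v\in C_{m+1}$, then $|uv|\ge\alpha\rho^d/2$, and the direction from $u$ to $v$ is within $\Delta/4$ of $\theta_m$.*

*(b) The edge $e_m$, directed from $C_{m-1}$ to $C_{m+1}$, has direction exactly $\theta_m$.*

*Proof.* We draw the hierarchy from the bottom up, and only ever translate the drawing of a part. Let $\delta=2\rho^{d+1}$ be the bound on the diameter of the parts.

Suppose that there are three parts. The directions $\theta_3+\pi$, $\theta_1+\pi$ and $\theta_2+\pi$ lie in $S_4$, $S_0$ and $S_2$, at distance at least $\alpha$ from the ends of these sectors. Consecutive ones therefore differ by an angle between $\omega+2\alpha$ and $\pi-2\alpha$. Hence there is a triangle $z_1z_2z_3$ in which the direction from $z_{m-1}$ to $z_{m+1}$ is $\theta_m$ for all $m$, and the sine of each of its angles is at least $\alpha$. Scale it so that its longest side has length $\rho^d$. Every side then has length at least $\alpha\rho^d$.

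Place each part $C_j$ with one of its vertices at $z_j$. The component of $e_m$ perpendicular to $\theta_m$ now has size at most $2\delta$. Translate $C_2$ by at most $2\delta$ to cancel this component for $e_3$. The components for $e_1$ and $e_2$ are then at most $4\delta$ and $2\delta$. We cancel both by translating $C_3$ over a distance of at most $6\delta/\alpha$. If there are two parts, we use a segment of length $\rho^d$ and only the first translation.

Every vertex of $C_j$ is now within $7\delta/\alpha$ of $z_j$. So a vector between two parts differs from the corresponding side by at most
$$\frac{14\delta}{\alpha}=\frac{28\rho^{d+1}}{\alpha}=0.14\,\Delta\cdot\alpha\rho^d ,$$
which is at most $0.14\Delta$ times the length of that side. This gives (a), (b) and the bound on the diameter. $\square$

Any two vertices are separated by exactly one split. By Lemma 10, the direction from one to the other is at distance between $\alpha$ and $3\alpha$ from the nearest multiple of $\omega$. We call this multiple their *heading*. The definition of $\theta_m$ gives the following.

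**Observation 11.** *Suppose that $C_l$ leads $C_k$. Then the heading from any vertex of $C_k$ to any vertex of $C_l$ is $\nu_l$, and the reverse heading is $\bar\nu_l$.*

## 5 Convexity

**Lemma 12.** *The drawing satisfies the conditions of Lemma 5. Moreover, along every inner face and along the outer cycle, the direction increases by at least $\eta$ from each edge to the next.*

*Proof.* Let $\varphi$ be an inner face of $G$. The endpoints of each of its edges are separated in one split, in which a walk crosses the edge to leave or enter $\varphi$. Lemmas 3, 4 and 10 give the labels and the direction of the edge, as traversed by $\varphi$.

| The $m$-walk | Labels in $\varphi$ | Sector |
|---|---|---|
| leaves $\varphi$ | $(m+1,m-1)$ | $S_{2m+4}$ |
| enters $\varphi$ | $(m-1,m)$, $(m,m)$ or $(m,m+1)$ | $S_{2m+1}$ |

Thus an edge labelled $(i,i)$ lies in $S_{2i+1}$, and the edge labelled $(i,i+1)$ lies in $S_{2i+1}$, $S_{2i+2}$ or $S_{2i+3}$. By (S3), the sectors never go backwards as we traverse $\varphi$, and they make exactly one full turn. Directions in different sectors differ by at least $2\alpha$. It remains to compare edges in the same sector. These are edges through which walks of the same colour $m$ enter $\varphi$.

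Let $C$ be the deepest cluster that $\varphi$ is inside, and let $f$ be the face used to split it. After this split, $\varphi$ has two or three traces. By Lemma 9(a), each of them passes its side on to all smaller clusters. Whenever an $m$-walk enters $\varphi$ in a later split, $\varphi$ is its exit. By Lemma 10(b), the edge that it crosses has direction exactly
$$(2m+1)\omega+\beta(\varphi)+r\eta\qquad\text{or}\qquad(2m+2)\omega-\beta(\varphi)+r\eta ,$$
according to whether the edge lies in a trace with side $m+1$ or $m-1$. Since $r$ increases along $\varphi$, the edges within one trace are in the right order and at least $\eta$ apart. We distinguish three cases.

**Case 1.** $\varphi=f$. Only the trace in $C_m$ has vertices labelled $m$, so all the edges in question lie in this trace.

**Case 2.** $\varphi\neq f$ lies on the $l$-walk from $f$, where $l\ne m$. By Lemma 9(b), one of its two traces has side $m$. No vertex of this trace is labelled $m$, so all the edges in question lie in the other one.

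**Case 3.** $\varphi\neq f$ lies on the $m$-walk from $f$. Let $e$ be the edge through which this walk enters $\varphi$. The edges before $e$ lie in the trace in $C_{m-1}$, which has side $m+1$. Their directions are within $\beta(\varphi)+\Delta/4$ of the lower end of the sector. The edges after $e$ lie in the trace in $C_{m+1}$, which has side $m-1$. Their directions are within $\beta(\varphi)$ of the upper end.

The exit $x_m$ of $C$ has $b(x_m)<b(\varphi)$, so $\beta(x_m)\ge\beta(\varphi)+\Delta$. By Lemma 10(a), the direction of $e$ is at distance at least $\beta(\varphi)+\Delta/2$ from both ends of the sector. So $e$ fits between the two groups, with a margin of at least $\Delta/4\ge\eta$.

Finally, consider the outer cycle of $G$. Each of its edges lies on a face $o_m$, in which both endpoints have label $m$. It is therefore crossed by an $m$-walk whose exit is $o_m$. As $o_m$ always has side $m+1$, the edge has direction exactly $(2m+1)\omega+2\alpha+r\eta$ when traversed by $o_m$, that is, clockwise around $G$. Here $r$ decreases along $o_m$, and the next face in clockwise order is $o_{m-1}$. So the directions decrease, in steps of at least $\eta$, and make one full turn. Reversing the traversal completes the proof. $\square$

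## 6 Routing

We first show that there are always edges that point in roughly the right direction and are not too long. The next lemma handles destinations with heading $\nu_l$, and the one after it handles those with heading $\bar\nu_m$.

**Lemma 13.** *Suppose that $C_l$ leads $C_k$ in the split of a cluster $C$. Let $s\in C_k$, and let $su$ be its outgoing edge of colour $l$. Then $u\in C_k\cup C_l$, and the heading from $s$ to $u$ is within $\omega$ of $\nu_l$.*

*Proof.* Let $m$ be the third index. Since $C_k$ follows $C_l$, we have $\sigma(x_m)=k$. So $s$ has label $k$ in $f$, but not in $x_m$. By Lemma 3(a), one of the gates crossed between $f$ and $x_m$ lies on $P_l(s)$. Both endpoints of this gate are in $C$, so Observation 6 shows that $u\in C$. By (S2), $u\in C_k\cup C_l$.

Now consider the split that separates $s$ from $u$. By (S2), it puts $u$ in the part with index $l$, and $s$ in a part with some other index $j$. By Observation 11, the heading is $\nu_l$ or $\bar\nu_j$. $\square$

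**Lemma 14.** *Let $C$ be a cluster of the hierarchy. Every vertex $s\in C$ other than $p_m(C)$ has a neighbour $u\in C$ such that the heading from $s$ to $u$ is within $\omega$ of $\bar\nu_m$.*

*Proof.* The headings in question are $\nu_{m+1}$, $\bar\nu_m$ and $\nu_{m-1}$. We use induction on $|C|$. If $C$ is a single vertex, there is nothing to prove. Otherwise let $C_j$ be the part that contains $s$. If $s\ne p_m(C_j)$, we apply the inductive hypothesis to $C_j$. So assume that $s=p_m(C_j)$.

If $j=m$, then $s$ has a neighbour in another part $C_l$, by Lemma 9(d). The heading to this neighbour is $\nu_l$ or $\bar\nu_m$.

If $j\ne m$, then $p_m(C_j)\ne p_m(C)$. By Lemma 9(c), $s$ is an endpoint of $e_m$, and the other endpoint lies in a part $C_l$ that leads $C_j$, where $l\neq m$. The heading to it is $\nu_l$. $\square$

**Lemma 15.** *For any two distinct vertices $s$ and $t$, there is a neighbour $u$ of $s$ with $|st|-|ut|\ge(\tfrac12-7\alpha)\,|su|$.*

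*Proof.* Consider the split that separates $s$ from $t$. Let $d$ be its depth, and let $s\in C_k$ and $t\in C_l$. By Lemma 10, every part has diameter at most $2\rho^{d+1}\le\alpha|st|$.

If $C_l$ leads $C_k$, the heading from $s$ to $t$ is $\nu_l$, and we take $u$ from Lemma 13. If $C_k$ leads $C_l$, the heading is $\bar\nu_k$. We then take $u$ from Lemma 14, applied to $C_k$, if $s\ne p_k(C_k)$, and from Lemma 9(d) otherwise. This puts us in one of three cases.

**Case 1.** $u\in C_k$, and the headings from $s$ to $u$ and to $t$ are within $\omega$ of each other. Then $\gamma=\angle ust\le\omega+6\alpha$ and $|su|\le\alpha|st|$. The law of cosines and the inequality $\sqrt{1+x}\le1+x/2$ give
$$|ut|\ \le\ |st|-|su|\cos\gamma+\frac{|su|^2}{2|st|}\ \le\ |st|-\Bigl(\frac12-6\alpha-\frac\alpha2\Bigr)|su| .$$

**Case 2.** $u\in C_l$. Then $|ut|\le\alpha|st|$.

**Case 3.** $u$ lies in the third part $C_j$, and $C_k$ leads both $C_j$ and $C_l$. The headings from $s$ to $u$ and to $t$ are both $\bar\nu_k$, so $\angle ust\le6\alpha$. The heading from $u$ to $t$ is $\nu_l$ or $\bar\nu_j$, so $\sin\angle sut\ge\sin(\omega-6\alpha)>3/4$. By the law of sines, $|ut|\le8\alpha|st|$.

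In the last two cases, $|st|-|ut|\ge(1-8\alpha)|st|$ and $|su|\le(1+8\alpha)|st|$. Since $\alpha\le1/100$, it follows that $|st|-|ut|\ge|su|/2$. $\square$

All that remains is to move the vertices onto a grid.

*Proof of Theorem 1.* The drawing of Lemma 10 has diameter at most 2, and any two vertices are at distance at least $\mu=\alpha\rho^L$. Move each vertex to the nearest point of a square grid with spacing $\eta\mu/10$.

This changes the direction of each edge by less than $\eta/2$. By Lemmas 5 and 12, the new drawing is planar and strictly convex, and it has the given embedding.

Every distance changes by at most $\eta\mu/5$, and $\eta\le\alpha/8$. So Lemma 15 still holds with $\frac12-8\alpha$ in place of $\frac12-7\alpha$. As $\alpha=\varepsilon/100$, this constant is at least $1/(2+\varepsilon)$.

After scaling the spacing to 1, the side length of the grid is
$$O\!\left(\frac1{\eta\mu}\right)\ =\ O\!\left(\frac{nL}{\alpha^2}\left(\frac{200L}{\alpha^3}\right)^{L}\right).$$
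Since $L=O(\log n)$, its logarithm is $O(\log n\cdot\log(\varepsilon^{-1}\log n))$. $\square$

## 7 Conclusions and open problems

We have shown that every 3-connected planar graph has a greedy drawing that is both strictly convex and succinct, and on which a memoryless greedy rule has routing ratio $2+\varepsilon$. In particular, no such graph needs exponential area for a planar or convex greedy drawing.

Can the grid be made polynomial? Our extra factor of $\log\log n$ in the number of bits comes from a single place. In Case 3 of Lemma 12, an edge that is cut later must be closer to the end of its sector than the edge that was cut first. This can happen on each of $\Theta(\log n)$ levels, so each level may use up only an angle of $O(1/\log n)$. The parts must then be smaller than their cluster by a logarithmic factor, rather than a constant one. A way to regain this angle every few levels would give $O(\log n)$ bits.

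The constant 2 comes from the angle of $\pi/3$ between neighbouring headings. We do not know whether succinct convex drawings can support greedy routing with ratio $1+\varepsilon$.
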